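\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{times}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\defi}[1]{\textbf{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\an}{{\operatorname{an}}}
\newcommand{\Ob}{{\Omega^\flat}}
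\newcommand{\tH}{\widetilde{H}}
\newcommand{\hH}{\widehat{H}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}

\title[$p$-adic proximity over arbitrary residue fields]{$p$-adic proximity on semiabelian varieties over arbitrary residue fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we determine which bounded finite rank subgroups of a semiabelian variety over a non-archimedean field of mixed characteristic keep a positive distance from every subvariety, apart from the points lying on it. They are the subgroups whose image in every quotient is discrete. No hypothesis is made on the residue field, and when it is transcendental over $\F_p$ there are examples of positive rank. The criterion also holds for certain groups of infinite rank. In rank zero, it gives the Tate--Voloch conjecture over every non-archimedean field of mixed characteristic. Using Raynaud uniformization and tilting, we split each point into a tropical part, a constant part and a part in a formal group. We then descend the formal group, up to isogeny, to a finite field, and show that the Zariski closure of any Berkovich limit of such points is a coset.
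\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The study of the $p$-adic distance from torsion points to subvarieties goes back to Tate and Voloch \cite{TV}, who showed that a linear form in roots of unity either vanishes or is bounded away from zero in $\Cp$. They conjectured that the same happens for any closed subvariety $X$ of a semiabelian variety $A$ over $\Cp$: there should be an $\varepsilon>0$ such that every torsion point $P$ obeys
\begin{equation}\label{e:tv}
P\in X\quad\text{or}\quad d(P,X)\geq\varepsilon .
\end{equation}
This is a metric companion to the Manin--Mumford conjecture, proved by Raynaud \cite{Ray83}, which describes the torsion points lying on $X$. Such a bound controls local height functions on torsion points, and so it enters into questions of integrality and logarithmic equidistribution \cite{dJLoS,dJLaS}. We summarize the literature below; see \cite{Vol} for a survey.

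\begin{itemize}
\item Scanlon proved the conjecture when $A$ is defined over a finite extension of $\Q_p$, first for prime-to-$p$ torsion \cite{Sca98} and then for all torsion \cite{Sca99}. He applies the model theory of difference fields to equations satisfied by the Galois action on torsion points. Corpet \cite{Cor} gave another proof, in which a sequence of counterexamples is replaced by a single point over an ultrapower.
\item Buium \cite{Bui} proved an analogue for periodic points of lifts of Frobenius. Xie \cite{Xie} brought perfectoid spaces and tilting to this dynamical problem. Qiu \cite{Qiu} used them to treat ordinary CM points on Siegel spaces and to reprove Raynaud's theorem.
\item Serban \cite{Ser} obtained versions for certain formal groups and rigid spaces over $p$-adic fields. In characteristic $p$, de Jong--Looper--Shokrieh \cite{dJLoS} treated prime-to-$p$ torsion on abelian varieties over global function fields.
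\end{itemize}

The dichotomy \eqref{e:tv} makes sense over any complete algebraically closed field $C$ of characteristic $0$ whose residue field $k$ has characteristic $p$. Fields with $k\neq\Fbar$ appear as soon as one puts a Gauss valuation on the function field of the base of a family. Two tools are missing in this generality. The variety $A$ need not descend to a discretely valued field, so there may be no useful Galois action. Moreover, its reduction need not be defined over a finite field, so there is no Frobenius endomorphism.

There is also a new question. If $k=\Fbar$, every non-torsion point of an abelian variety has multiples converging to the origin, and \eqref{e:tv} fails for every group of positive rank. For larger $k$, there are discrete subgroups of positive, and even infinite, rank. One source of them is the group $p^\infty A(C_0)=\bigcap_m p^mA(C_0)$ attached to a discretely valued field $C_0$; highly $p$-divisible points lying on a subvariety have been studied in \cite{Ray83,Scar}. Our aim is to decide when \eqref{e:tv} holds for such groups, with $k$ arbitrary. Call a subgroup $\Gamma\subset A(C)$ \emph{thin} if it has finite rank, or has finite rank modulo a group $p^\infty A(C_0)$ (Definition~\ref{d:thin}). We prove the following for every semiabelian variety $A$ over $C$.

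\begin{itemize}
\item If a point of the Berkovich space $A^\an$ is a cluster point of a sequence in a thin subgroup, then its Zariski closure is a translate of a semiabelian subvariety (Theorem~\ref{t:limit}).
\item A bounded thin subgroup satisfies \eqref{e:tv} for every $X$, with $\varepsilon$ depending on $X$, if and only if its image in $A/S$ is discrete for every semiabelian subvariety $S$ (Theorem~\ref{t:criterion}). Boundedness is automatic for abelian varieties.
\item In particular, torsion points satisfy \eqref{e:tv} over every non-archimedean field of mixed characteristic (Corollary~\ref{c:tv}). The original conjecture is the case $C=\Cp$.
\end{itemize}

The proof works by first describing limits in characteristic $p$ and then carrying the description back to $A$. We lift points to the Raynaud extension of $A$ and split off their tropicalizations. What remains is an integral point of a semiabelian scheme, with special fiber $H$. After tilting, it is the sum of a $k$-point of $H$ and a point of the formal group $\hH$. For a thin subgroup, the latter lies in a fixed finite dimensional $\Q_p$-vector space. The use of tilting follows \cite{Xie,Qiu}, it was combined with Raynaud uniformization in \cite{BGH}, and we take limits in an ultrapower as in \cite{Cor}.

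Although $H$ has no Frobenius endomorphism, we can find one on a formal group isogenous to $\hH$. What matters is that the isogeny is defined over a subfield of $k$ containing only finitely many elements algebraic over $\F_p$. We expand a sequence of points in powers of this Frobenius, one order of magnitude at a time, and treat the tropical part along with it. Frobenius expansions are familiar from work on the Mordell--Lang conjecture in characteristic $p$ \cite{AV,MS}, as is the passage to formal groups \cite{Zie}. The outcome is that, after a translation, the limit is defined over a trivially valued field. Such a point can be moved without changing its image in $A^\an$, and we compare the resulting tangent directions with the stabilizer of its Zariski closure.

The argument does not rely on the Manin--Mumford or Mordell--Lang theorems. It has two limitations:
\begin{itemize}
\item It proceeds by compactness, and gives no explicit value of $\varepsilon$.
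\item It uses both that $C$ has characteristic $0$ and that $k$ has characteristic $p$. We make no claim in equal characteristic.
\end{itemize}

Here is the plan of the paper. In Section~\ref{s:prelim}, we fix our conventions. Section~\ref{s:unif} decomposes points by means of uniformization and tilting. Section~\ref{s:frob} constructs the Frobenius and studies the values of power series along its orbits. In Section~\ref{s:charp}, we describe limits in characteristic $p$, and their Zariski closures in $A$ are determined in Section~\ref{s:closure}. We prove the main theorems in Section~\ref{s:main}. Section~\ref{s:examples} gives examples of positive and of infinite rank.

\section{Preliminaries}\label{s:prelim}

Fix a prime $p$. Let $C$ be an algebraically closed field of characteristic $0$, complete for a real valuation $v$ with $v(p)>0$. Its residue field is $k$. For a valued field $K'$, write $\cO_{K'}$ for the valuation ring and $\fm_{K'}$ for its maximal ideal.

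Let $K=C^\flat$ be the tilt of $C$ \cite[Section~3]{Sch}. It is a complete algebraically closed field of characteristic $p$. There is a multiplicative map $x\mapsto x^\sharp$ from $K$ to $C$ which preserves valuations. It induces a ring isomorphism $\cO_K/t\cong\cO_C/\varpi$ whenever $0<v(t)=v(\varpi)\leq v(p)$.

\subsection{Distances and Subgroups}

Let $A$ be a semiabelian variety over $C$, written additively. A \defi{coset} is a translate of a semiabelian subvariety by a point of $A(C)$. Recall that if $A$ is defined over an algebraically closed subfield, then so are all of its semiabelian subvarieties.

A point of the Berkovich space $A^\an$ \cite{Ber} is a point of the scheme $A$ together with an absolute value on its residue field extending that of $C$. Its \defi{Zariski closure} is the closure of this scheme-theoretic point. A subset of $A(C)$ is \defi{bounded} if it is relatively compact in $A^\an$.

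Let $X\subset A$ be a closed subvariety. Choose an immersion $A\subset\mathbb{P}^N$ and homogeneous polynomials $f_1,\dots,f_m$ whose common zero locus in $A$ is $X$, and set
\[d(P,X)=\max_i\frac{|f_i(P)|}{\max_j|P_j|^{\deg f_i}}.\]
This formula defines a continuous function on $A^\an$ which vanishes exactly on $X^\an$.

\begin{defn}
A bounded set $\Sigma\subset A(C)$ has the \defi{Tate--Voloch property} if for every closed subvariety $X\subset A$ there is an $\varepsilon>0$ such that $d(P,X)\geq\varepsilon$ for all $P\in\Sigma\setminus X$.
\end{defn}

By compactness, this does not depend on the choices made in defining $d$.

\begin{defn}\label{d:thin}
A subgroup $\Gamma\subset A(C)$ is \defi{thin} if one of the following holds:
\begin{enumerate}
\item $\Gamma$ has finite rank, that is, $\dim_\Q\Gamma\otimes\Q<\infty$; or
\item $A$ is defined over a complete discretely valued subfield $C_0\subset C$ with perfect residue field, and the image of $\Gamma$ in $A(C)/p^\infty A(C_0)$ has finite rank.
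\end{enumerate}
\end{defn}

In the second case, we are free to replace $C_0$ by a finite extension. Consequently, the image of a thin subgroup in a quotient $A/S$ is thin.

\subsection{Formal Groups}

Let $\cG$ be a $p$-divisible formal group over $k$. Let $K'$ be a complete algebraically closed field, nontrivially valued, with $k\subset\cO_{K'}$. After choosing coordinates, a point $y\in\cG(\fm_{K'})$ is a tuple $(y_i)$ of elements of $\fm_{K'}$. The number $\val(y)=\min_i v(y_i)$ does not depend on the coordinates, and homomorphisms of formal groups over $k$ do not decrease it. For a subgroup $V\subset\cG(\fm_{K'})$ and a real number $a>0$, we have the subgroup
\[V_a=\{y\in V\mid \val(y)\geq a\}.\]

Multiplication by $p$ on $\cG$ is finite and flat, and has no linear term. Hence it is surjective on $\cG(\fm_{K'})$, and there is a constant $c_0$, depending only on $\cG$, such that
\begin{equation}\label{e:valp}
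2\val(y)\leq\val(py)\leq c_0\val(y).
\end{equation}
In particular, it is also injective, and the $\Z_p$-module $\cG(\fm_{K'})$ is a $\Q_p$-vector space.

\begin{lem}\label{l:lattice}
Let $V\subset\cG(\fm_{K'})$ be a finite dimensional $\Q_p$-subspace. Then each $V_a$ is a $\Z_p$-lattice in $V$, and $\val(y)\to\infty$ as $y\to0$ in $V$. If $\cG\neq0$, then $V$ does not contain $\cG(\fm_{K'})_a$.
\end{lem}

\begin{proof}
By \eqref{e:valp}, the $\Z_p$-submodule $V_a$ spans $V$ and contains no $\Q_p$-line. It is therefore a lattice, and in particular a neighborhood of $0$. This gives the first two assertions. The last holds because $V_a/V_{2a}$ is finite while $\cG(\fm_{K'})_a/\cG(\fm_{K'})_{2a}$ is infinite.
\end{proof}

\subsection{Ultrapowers}

Let $\cU$ be a non-principal ultrafilter on the natural numbers. The words ``almost all'' and ``limit'' refer to $\cU$. For a set $S$, let $S^*$ be the set of sequences in $S$ modulo equality for almost all indices. We view $S$ in $S^*$ as the constant sequences. The fields $C^*$ and $K^*$ carry valuations with values in the ordered field $\R^*$. Let $I\subset\R^*$ be the group of \defi{infinitesimals}, that is, of sequences with limit $0$.

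Let $\Omega$ be the ring of elements of $C^*$ whose valuation is larger than some real number, modulo the ideal of those whose valuation is larger than every real number. Write $\st$ for the quotient map. It is standard that $\Omega$, with the limit valuation, is a complete algebraically closed extension of $C$. Define $\Ob$ from $K$ in the same way. For $t$ and $\varpi$ as above, we have
\begin{equation}\label{e:omegamod}
\cO_\Ob/t\cong\cO_\Omega/\varpi,
\end{equation}
because both sides are obtained from $(\cO_K/t)^*\cong(\cO_C/\varpi)^*$ by inverting the elements of infinitesimal valuation.

Given a sequence of $\cO_C$-points of a scheme of finite type, almost all of them lie in a single affine open. They define an $\cO_C^*$-point and so, by applying $\st$, an $\cO_\Omega$-point. The corresponding point of the analytified generic fiber is the limit of the sequence. We use the same notation over $\cO_K$.

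\section{Uniformization and Tilting}\label{s:unif}

We will decompose the points of a thin subgroup into three parts.

\subsection{Raynaud Uniformization}\label{ss:raynaud}

We use uniformization in the following form. There is an extension $\cE$ of an abelian scheme over $\cO_C$ by a torus $\G_m^\ell$, with generic fiber $E$, and an exact sequence
\[0\to\Lambda\to E^\an\xrightarrow{\ \pi\ }A^\an\to0\]
in which $\pi$ is a topological covering and a local isomorphism, and $\Lambda\subset E(C)$ is finitely generated. There is a continuous proper \defi{tropicalization map} $\trop\colon E^\an\to\R^\ell$. On $E(C)$, it is a homomorphism with kernel $\cE(\cO_C)$ which is injective on $\Lambda$ and is the coordinatewise valuation on $\G_m^\ell(C)$. If $A$ is defined over a complete discretely valued field $C_0$, then after a finite extension of $C_0$, all of this is defined over $C_0$ and $A(C_0)=E(C_0)/\Lambda$.

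For abelian varieties, see \cite[Section~1]{BL} and \cite[Section~6.5]{Ber}. In general, one pulls $A$ back along the uniformization $E'\to A'$ of its abelian quotient. By the uniformization of the dual of $A'$ \cite[Section~6]{BL}, the resulting extension of $E'$ by a torus comes from the abelian quotient of $E'$. See also \cite[Section~4]{Ray94}.

\subsection{Universal Covers}

For a commutative group scheme $\mathcal{B}$ and a ring $R$, let $\widetilde{\mathcal{B}}(R)$ be the group of sequences $(x_0,x_1,\dots)$ in $\mathcal{B}(R)$ with $px_{m+1}=x_m$. The following rigidity is well known; compare \cite[Proposition~3.1.3]{SW}.

\begin{lem}\label{l:rigid}
Let $R$ be a local ring which is $\varpi$-adically complete for an element $\varpi$ dividing $p$. If $\mathcal{B}$ is a smooth commutative group scheme over $R$, then $\widetilde{\mathcal{B}}(R)\to\widetilde{\mathcal{B}}(R/\varpi)$ is bijective.
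\end{lem}

\begin{proof}
Let $\mathcal{B}_i$ be the kernel of the surjection $\mathcal{B}(R)\to\mathcal{B}(R/\varpi^i)$. The group $\mathcal{B}(R)$ is complete and separated for this filtration. For $i\geq1$, the quotient $\mathcal{B}_i/\mathcal{B}_{i+1}$ is an $R/\varpi$-module, so $p\mathcal{B}_i\subset\mathcal{B}_{i+1}$. The inverse map sends $(x_m)$ to $(\lim_i p^i\hat{x}_{m+i})_m$, where the $\hat{x}_m$ are arbitrary lifts.
\end{proof}

From here through Section~\ref{s:closure}, we suppose that $v(C^\times)=\R$. Let $H$ be the special fiber of $\cE$. We make three choices.

First, we choose a maximal subfield of $\cO_K$. As $K$ is algebraically closed, it maps isomorphically onto $k$. This makes $\cO_K$ and $\cO_C/p$ into $k$-algebras.

Second, the group schemes $\cE\otimes\cO_C/p$ and $H\otimes_k\cO_C/p$ are finitely presented, and they agree over $k=\varinjlim\cO_C/\varpi$, where $v(\varpi)$ decreases to $0$. So we may choose $\varpi$ with $0<v(\varpi)\leq v(p)$ and an isomorphism of group schemes
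\begin{equation}\label{e:triv}
\cE\otimes\cO_C/\varpi\cong H\otimes_k\cO_C/\varpi
\end{equation}
which is the identity on $\G_m^\ell$. We rescale $v$ so that $v(\varpi)=1$.

Third, since $\cO_K^\times$ is divisible, we may choose a homomorphism $\R\to K^\times$, written $\mu\mapsto t^\mu$, with $v(t^\mu)=\mu$. Put $t=t^1$. We use the same notation, coordinatewise, for $\R^\ell\to\G_m^\ell(K)$.

For a local $\varpi$-adically complete $\cO_C$-algebra $R$, Lemma~\ref{l:rigid} and \eqref{e:triv} give a homomorphism, functorial in $R$,
\[\theta_R\colon\tH(R/\varpi)\cong\widetilde{\cE}(R)\to\cE(R),\]
where the last arrow takes the zeroth component. Composing with reduction modulo $t$ and using \eqref{e:omegamod}, we get homomorphisms
\[\theta\colon\tH(\cO_K)\to\cE(\cO_C),\qquad\theta\colon\tH(\cO_\Ob)\to\cE(\cO_\Omega).\]
They commute with $\st$, applied to each component, by the uniqueness of lifts in Lemma~\ref{l:rigid}. The same lemma over $\cO_K$ shows that $\tH(\cO_K)\cong\widetilde{\cE}(\cO_C)$. Hence the first map $\theta$ is surjective, and its kernel is isomorphic to the $p$-adic Tate module of $E$.

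Let $\hH$ be the formal group of $H$, and set $M=\hH(\fm_K)$. Because $H(\cO_K)=H(k)\oplus M$ and $p$ is invertible on $M$, we have
\[\tH(\cO_K)=\tH(k)\oplus M,\]
where $y\in M$ is identified with $(p^{-m}y)_m$. Likewise, $\hH(\fm_\Ob)\subset\tH(\cO_\Ob)$. By \eqref{e:valp}, these identifications commute with $\st$ on any sequence in $M_a$, for $a>0$.

Let $V^{(0)}\subset M$ be the $\Q_p$-span of the projection of $\ker\theta$ to $M$. This projection takes values in $M_1$, because $\theta(x)$ is congruent to $x_0$ modulo $\varpi$. As $M_1$ is $p$-adically separated, the projection is $\Z_p$-linear. Therefore $V^{(0)}$ is finite dimensional.

\begin{prop}\label{p:decomp}
Let $\Gamma\subset A(C)$ be thin. For suitable choices above, there is a finite dimensional $\Q_p$-subspace $V\subset M$ such that every $Q\in E(C)$ with $\pi(Q)\in\Gamma$ can be written as
\[Q=\theta(u+y)+(t^\nu)^\sharp,\qquad u\in\tH(k),\quad y\in V,\quad\nu=\trop(Q).\]
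\end{prop}

\begin{proof}
Every $Q\in E(C)$ has such an expression with $y\in M$, and $Q\mapsto y$ is a well-defined homomorphism $E(C)\to M/V^{(0)}$. We must show that the image of $\pi^{-1}(\Gamma)$ spans a finite dimensional space. If $\Gamma$ has finite rank, then so does $\pi^{-1}(\Gamma)$, and any choices will do.

In the second case of Definition~\ref{d:thin}, it is enough to arrange that every $P\in p^\infty A(C_0)$ has a positive multiple in $\pi\theta(\tH(k))$. Enlarge $C_0$ as in Section~\ref{ss:raynaud}, and let $k'$ be its residue field. Teichm\"uller representatives give an embedding $k'\to\cO_K$, and we choose our maximal subfield to contain its image. Let $\varpi$ be a uniformizer of $C_0$. Then $\cO_{C_0}\to\cO_C/\varpi$ factors through $k'\subset k\subset\cO_C/\varpi$. This provides an isomorphism \eqref{e:triv} under which $\widetilde{\cE}(\cO_{C_0})$ reduces into $\tH(k)$.

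The group $\cE(\cO_{C_0})$ embeds in $A(C_0)$ with finitely generated cokernel. Let $N\geq1$ kill the torsion of this cokernel. Since multiplication by $p$ has finite fibers, $P$ is the zeroth component of some $(P_m)\in\widetilde{A}(C_0)$. Each $P_m$ is infinitely $p$-divisible, hence torsion in the cokernel. Thus $(NP_m)\in\widetilde{\cE}(\cO_{C_0})$, and $NP\in\pi\theta(\tH(k))$.
\end{proof}

\subsection{Constant Points}

\begin{defn}
A point $z=(z_m)\in\tH(\cO_\Ob)$ is \defi{constant} if $z_0$ is defined over a subfield of $\cO_\Ob$ containing $k$.
\end{defn}

The subfields of $\cO_\Ob$ are the trivially valued subfields of $\Ob$, and an algebraic extension of a trivially valued field is trivially valued. So all the components of a constant point are defined over one subfield of $\cO_\Ob$.

\begin{prop}\label{p:transport}
Let $z$ and $z'$ be constant points which agree modulo $\fm_\Ob$. Then $\theta(z)$ and $\theta(z')$ define the same point of $E^\an$.
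\end{prop}

\begin{proof}
Let $\bar{z}$ be the common reduction, and let $\kappa$ be the perfect closure of the field that its components generate over $k$. By constancy, the inclusion of $\kappa$ in the residue field has $k$-linear lifts $\iota,\iota'\colon\kappa\to\cO_\Ob$ with $z=\iota(\bar{z})$ and $z'=\iota'(\bar{z})$.

A ring homomorphism from a perfect field to $\cO_\Omega/\varpi$ lifts uniquely to a homomorphism from its Witt vectors to $\cO_\Omega$, and similarly for $\cO_C$. Let $R$ be the $p$-adic completion of $W(\kappa)\otimes_{W(k)}\cO_C$. It is local, since $R/\varpi=\kappa\otimes_k\cO_C/\varpi$. Using \eqref{e:omegamod}, we obtain from $\iota$ and $\iota'$ two $\cO_C$-algebra homomorphisms $R\to\cO_\Omega$. They take $\theta_R(\bar{z})\in\cE(R)$ to $\theta(z)$ and $\theta(z')$, respectively. It suffices to show that they induce the same absolute value on $R$.

Let $(e_i)$ be a basis of $\kappa$ over $k$. Every element of $R$ is a sum $\sum c_i[e_i]$, with $c_i\in\cO_C$ tending to $0$. Under either homomorphism, the Teichm\"uller elements $[e_i]$ map to elements of $\cO_\Omega$ whose residues are linearly independent over $k$. So the absolute value of the sum is $\max_i|c_i|$ in both cases.
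\end{proof}

\section{Frobenius on the Formal Group}\label{s:frob}

\subsection{Descent to a Finite Field}

By the Dieudonn\'e--Manin classification, $\hH$ is isogenous over $k$ to a formal group defined over $\F_p$. This is not enough for our purposes, because the coefficients of the isogeny may generate a field containing $\Fbar$. We avoid this by twisting.

\begin{prop}\label{p:descent}
There are a finite field $\F_q$ and a field $\F_q\subset k_0\subset k$ such that
\begin{enumerate}
\item $k_0$ and $\Fbar$ are linearly disjoint over $\F_q$,
\item $H$ is defined over $k_0$, and
\item there are a $p$-divisible formal group $G$ over $\F_q$ and an isogeny $\varphi\colon G\to\hH$ defined over $k_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a transcendence basis of $k$ over $\F_p$. Then $H$ is defined over a finite extension of the field that it generates. Let $k_1$ be the perfect closure of this extension, so that $k/k_1$ is Galois and $k_1\cap\Fbar$ is a finite field $\F_q$. Pick $\sigma\in\Gal(k/k_1)$ inducing the $q$th power map on $\Fbar$, and let $k_0$ be its fixed field. The group $\Gal(k/k_0)$ is procyclic and surjects onto $\Gal(\Fbar/\F_q)\cong\widehat{\Z}$. This surjection is therefore an isomorphism, and we have the first two properties.

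For the third, we use Dieudonn\'e theory \cite[Chapters III and IV]{Dem}: over a perfect field, $p$-divisible groups up to isogeny correspond to isocrystals with slopes in $[0,1]$. Let $(D,\Phi)$ be the isocrystal of $\hH$ over $k_0$, and let $D_k$ be its base change to $k$. Let $N$ be a common denominator of the slopes. By the Dieudonn\'e--Manin classification,
\[\bigoplus_{i\in\Z}\{x\in D_k\mid\Phi^Nx=p^ix\}\]
is a form of $D_k$ over $W(\F_{p^N})[1/p]$. It is stable under $\Phi$ and $\Gal(k/k_0)$. Its span $D'$ over $W(\Fbar)[1/p]$ thus carries a continuous semilinear action of $\Gal(k/k_0)=\Gal(\Fbar/\F_q)$. The Dieudonn\'e module cuts out a stable lattice in $D'$. By Hilbert's Theorem~90 and successive approximation, $D'$ has a basis of invariant vectors. The invariants therefore form an isocrystal over $\F_q$ whose base change to $k_0$ is $D$. Let $G$ be a $p$-divisible group over $\F_q$ with this isocrystal. It is isogenous to $\hH$ over $k_0$, and hence is connected.
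\end{proof}

Fix $k_0$, $G$ and $\varphi$, and coordinates on $G$ over $\F_q$. The Frobenius endomorphism $F$ of $G$ acts on $G(\fm_K)$ by raising coordinates to the $q$th power. It is bijective, and $\val(Fy)=q\val(y)$. Because $\End(G)$ is a finite $\Z_p$-module, every finite dimensional subspace of $G(\fm_K)$ lies in a finite dimensional subspace stable under $F$, and so under $F^{-1}$. The isogeny $\varphi$ induces an isomorphism of $\Q_p$-vector spaces $G(\fm_K)\to M$.

\subsection{Power Series along Frobenius Orbits}

In this subsection, $j=(j_n)\in\Z^*$ is a sequence with limit $-\infty$. For $c\in K$, write $c^{q^j}\in K^*$ for the sequence $(c^{q^{j_n}})$.

\begin{lem}\label{l:disjoint}
The map $k_0\otimes_{\F_q}k\to k^*$ given by $b\otimes c\mapsto bc^{q^j}$ is injective.
\end{lem}

\begin{proof}
Let $\sum b_i\otimes c_i$ be in the kernel, with the $b_i$ linearly independent over $\F_q$, hence over $\Fbar$. Then $\sum b_i^{q^m}c_i=0$ for arbitrarily large integers $m$. The field generated over $\Fbar$ by the $b_i$ and $c_i$ has a real valuation with residue field $\Fbar$: take a monomial valuation with $\Q$-linearly independent weights at a smooth point of a model. The $\Fbar$-span of the $b_i$ then has a basis $(e_l)$ of elements with distinct valuations. Writing $b_i=\sum_l\lambda_{il}e_l$ for an invertible matrix $(\lambda_{il})$ over $\Fbar$, we get
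\[\sum_l\Big(\sum_i\lambda_{il}^{q^m}c_i\Big)e_l^{q^m}=0.\]
The inner sums take only finitely many values as $m$ varies. For large $m$, the nonzero terms of the outer sum therefore have distinct valuations. Hence all the inner sums vanish, and so do the $c_i$.
\end{proof}

\begin{lem}\label{l:fg}
Let $B\subset K^*$ be a finitely generated $k_0$-subalgebra. The kernel of
\[\psi\colon B\otimes_{\F_q}k\to K^*,\qquad b\otimes c\mapsto bc^{q^j},\]
is a finitely generated ideal.
\end{lem}

\begin{proof}
By Lemma~\ref{l:disjoint}, we may view $R=k_0\otimes_{\F_q}k$ and its fraction field $Q$ as subrings of $K^*$. Generators of $B$ give a map from a polynomial ring $R[Y]$ to $K^*$, and it is enough to show that its kernel $\fp$ is finitely generated.

The kernel $\fp_Q$ of $Q[Y]\to K^*$ is finitely generated. After clearing denominators, its generators lie in $R'[Y]$, where $R'=k_0'\otimes_{\F_q}k'$ for finitely generated extensions $k_0'\subset k_0$ and $k'\subset k$ of $\F_q$. The ring $R'$ is Noetherian, so $\fp'=\fp\cap R'[Y]$ is finitely generated. Now, $R'[Y]/\fp'$ is torsion-free over $R'$, so it embeds in a direct sum of copies of the fraction field $Q'$ of $R'$. As $R$ is free over $R'$, the module $R[Y]/\fp'R[Y]$ embeds in a direct sum of copies of $R\otimes_{R'}Q'\subset Q$. It is thus torsion-free over $R$, and injects into $Q[Y]/\fp'Q[Y]=Q[Y]/\fp_Q$. Hence $\fp=\fp'R[Y]$.
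\end{proof}

For a convex subgroup $\Delta\subset\R^*$, we say that a subfield $L\subset K^*$ is \defi{$\Delta$-valued} if $v(L^\times)\subset\Delta$. We will use the convex subgroups
\[o(q^j)=q^jI,\qquad O(q^j)=q^j(\R+I).\]

Let $B\subset\cO_K^*$ be a finitely generated $k_0$-subalgebra. Because $B$ is finitely presented, its inclusion is represented by $k_0$-algebra homomorphisms $\beta_n\colon B\to\cO_K$, defined for almost all $n$. Any two choices agree for almost all $n$. For $f=\sum_\alpha b_\alpha X^\alpha\in B[[X_1,\dots,X_e]]$ and $w\in\fm_K^e$, we define $f(w^{q^j})\in\cO_K^*$ to be the sequence
\begin{equation}\label{e:eval}
\sum_\alpha\beta_n(b_\alpha)(w^\alpha)^{q^{j_n}}.
\end{equation}
The next result says that this value cannot be unusually small without being zero.

\begin{prop}\label{p:dichotomy}
Suppose that $B$ and $k^*$ are contained in an $o(q^j)$-valued field $L$. Then $f(w^{q^j})$ is either zero or has valuation in $O(q^j)$.
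\end{prop}

\begin{proof}
For each real $a$, the elements of valuation at least $a$ have finite codimension in the ring $k[w]\subset\cO_K$. So the valuations of the nonzero elements of $k[w]$ form a sequence $a_0<a_1<\cdots$ which is finite or tends to infinity. Pick $e_i\in k[w]$ of valuation $a_i$. Because $k$ is the residue field of $K$, we can expand
\[w^\alpha=\sum_ic_{\alpha,i}e_i,\qquad c_{\alpha,i}\in k,\]
with $c_{\alpha,i}=0$ when $a_i<v(w^\alpha)$. Thus $d_i=\sum_\alpha b_\alpha\otimes c_{\alpha,i}$ is a finite sum, and lies in $B\otimes_{\F_q}k$. The map $\psi$ of Lemma~\ref{l:fg} is represented by the homomorphisms $\psi_n(b\otimes c)=\beta_n(b)c^{q^{j_n}}$, which take values in $\cO_K$. The sum \eqref{e:eval} equals
\[\sum_i\psi_n(d_i)\,e_i^{q^{j_n}}.\]

By Lemma~\ref{l:fg}, almost all of the $\psi_n$ vanish on the whole of $\ker\psi$. So if $\psi(d_i)=0$ for every $i$, then $f(w^{q^j})=0$. Otherwise, let $i$ be the first index with $\psi(d_i)\neq0$. Since $\psi(d_i)\in L$, the $i$th term has valuation in $q^ja_i+o(q^j)$. The sum of the later terms, if there are any, has valuation at least $q^ja_{i+1}$. Hence the valuation of $f(w^{q^j})$ is that of the $i$th term.
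\end{proof}

\section{Limits in Characteristic $p$}\label{s:charp}

For $\mu=(\mu_n)\in\R^*$, let $t^\mu\in K^*$ be the sequence $(t^{\mu_n})$. For a convex subgroup $\Delta\subset\R^*$, set
\[L_\Delta=k^*(t^\mu\mid\mu\in\Delta)\subset K^*.\]
These monomials will account for the tropical part of a point. For $s\in H(K^*)$, write $L_\Delta(s)$ for the field generated over $L_\Delta$ by the coordinates of $s$.

\begin{thm}\label{t:charp}
Let $V\subset M$ be a finite dimensional $\Q_p$-subspace, and let $x\in H(\cO_K^*)$ be given by a sequence in $H(k)\oplus V$. Then there are $\delta\in M$ and $s\in H(\cO_K^*)$ such that $\st(s)=\st(x)-\delta$ and $L_I(s)$ is $I$-valued.
\end{thm}

The proof is an induction on the convex subgroups of $I$, which are totally ordered by inclusion. Lemma~\ref{l:successor} is the successor step and Lemma~\ref{l:union} is the limit step.

Choose a finite dimensional $F$-stable subspace $V'\subset G(\fm_K)$ with $V\subset\varphi(V')$. Choose an affine open $U\subset H$, defined over $k_0$, with $x\in U(\cO_K^*)$. For $r\in(V')^*$, set $x_r=x-\varphi(r)$. Then $x_r\in U(\cO_K^*)$, and every regular function $h\in k[U]$ obeys
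\begin{equation}\label{e:close}
v\big(h(x_r)-h(x)\big)\geq\val(r).
\end{equation}
For $\mu\in\R^*\cup\{\infty\}$, we write $\mu>\Delta$ if $\mu$ is larger than every element of $\Delta$. In that case, $\mu/m>\Delta$ for every integer $m\geq1$.

\begin{defn}
A convex subgroup $\Delta\subset I$ is \defi{good} if there is an $r\in(V')^*$ such that $\val(r)>\Delta$ and $L_\Delta(x_r)$ is $\Delta$-valued. We call $r$ a \defi{witness} for $\Delta$.
\end{defn}

The zero subgroup is good, since we can choose $r$ with $x_r\in H(k^*)$.

\begin{lem}\label{l:monomial}
Let $\Delta\subset\Delta'$ be convex subgroups. If $L_\Delta(s)$ is $\Delta$-valued, then $L_{\Delta'}(s)$ is $\Delta'$-valued.
\end{lem}

\begin{proof}
Every element of $L_{\Delta'}(s)$ is a quotient of finite sums $\sum c_it^{\mu_i}$, where $c_i\in L_\Delta(s)$ and the $\mu_i\in\Delta'$ are distinct modulo $\Delta$. The nonzero terms of such a sum have distinct valuations, all in $\Delta'$.
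\end{proof}

\begin{lem}\label{l:successor}
Every good subgroup $\Delta\neq I$ is properly contained in a good subgroup.
\end{lem}

\begin{proof}
Let $r$ be a witness for $\Delta$. If $\val(r)>I$, then $r$ is a witness for $I$ by Lemma~\ref{l:monomial}. Otherwise, $\val(r)$ is a positive infinitesimal. Define $j\in\Z^*$ by $q^j\leq\val(r)<q^{j+1}$. Then $j$ has limit $-\infty$, and
\[\Delta\subset o(q^j)\subsetneq O(q^j)\subset I.\]
The sequence $F^{-j}r$ lies in $V'_1$, which is compact by Lemma~\ref{l:lattice}. Let $y\in V'$ be its limit, and put $r'=r-F^jy$. By the same lemma, $\val(F^{-j}r-y)$ is larger than every real number, so $\val(r')>O(q^j)$. We claim that $r'$ is a witness for $O(q^j)$.

The field $L=L_{o(q^j)}(x_r)$ is $o(q^j)$-valued by Lemma~\ref{l:monomial}. The field $L_{O(q^j)}(x_{r'})$ is the fraction field of the $L$-algebra generated by the elements
\[(t^a)^{q^j}\quad(a\in\R_{>0}),\qquad h(x_{r'})=h\big(x_r+\varphi(y^{q^j})\big)\quad(h\in k_0[U]).\]
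Since $\varphi$ and the group law of $H$ are defined over $k_0$, there is a Taylor expansion
\[h\big(\,\cdot+\varphi(X)\big)=\sum_\alpha h_\alpha(\,\cdot\,)X^\alpha,\qquad h_\alpha\in k_0[U].\]
The values $h_\alpha(x_r)$ all lie in the image of $k_0[U]$, which is a finitely generated $k_0$-subalgebra of $L\cap\cO_K^*$.

Take an element of our $L$-algebra, and multiply it by an element of $L^\times$ so that it becomes a polynomial in the above generators with coefficients in $L\cap\cO_K^*$. It then has the form $f(w^{q^j})$. Here $w$ consists of the coordinates of $y$ and finitely many $t^a$, and the coefficients of $f$ lie in a finitely generated $k_0$-subalgebra of $L\cap\cO_K^*$. By Proposition~\ref{p:dichotomy}, it is zero or has valuation in $O(q^j)$. This proves the claim.
\end{proof}

\begin{lem}\label{l:union}
The union $\Delta$ of all good subgroups is good.
\end{lem}

\begin{proof}
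For $h\in L_\Delta[U]$, the valuation of $h(x)$ is bounded below by an element of $\Delta$. Hence
\[\fa=\{h\in L_\Delta[U]\mid v(h(x))>\Delta\}\]
is an ideal. Let $h_1,\dots,h_m$ generate it. Their coefficients lie in $L_{\Delta_0}$ for some good $\Delta_0$.

Let $\Delta'\supset\Delta_0$ be good, with witness $r'$. The nonzero coefficients of the $h_i$ have valuations in $\Delta'$, so \eqref{e:close} gives $v(h_i(x_{r'}))>\Delta'$. But $h_i(x_{r'})$ belongs to a $\Delta'$-valued field. Therefore
\begin{equation}\label{e:exact}
h_1(x_{r'})=\dots=h_m(x_{r'})=0.
\end{equation}

Represent $x$ by a sequence $(x^{(n)})$, and $h_i$ by a sequence of functions $h_i^{(n)}\in K[U]$. Let
\[\Sigma_n=\{y\in V'\mid h_i^{(n)}(x^{(n)}-\varphi(y))=0\text{ for all }i\}.\]
By \eqref{e:exact}, this set is non-empty for almost all $n$. Choose $r_n\in\Sigma_n$ with
\[\val(r_n)\geq\min\Big(1,\ \tfrac12\sup_{y\in\Sigma_n}\val(y)\Big),\]
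and let $r=(r_n)$. Then every element of $\fa$ vanishes at $x_r$. For $\Delta'$ and $r'$ as above, \eqref{e:exact} gives $\val(r)\geq\min(1,\val(r')/2)>\Delta'$. Hence $\val(r)>\Delta$.

Finally, let $h\in L_\Delta[U]$. If $v(h(x_r))\notin\Delta$, then $v(h(x_r))>\Delta$. By \eqref{e:close}, this implies $h\in\fa$, and so $h(x_r)=0$. Thus $L_\Delta(x_r)$ is $\Delta$-valued.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:charp}]
By Lemma~\ref{l:union}, there is a largest good subgroup, and by Lemma~\ref{l:successor}, it is $I$. Let $r$ be a witness and set $s=x_r$. Since $\val(r)>I$, there is a real $a>0$ such that almost all terms of $r$ lie in the compact set $V'_a$. Let $y\in V'$ be their limit, and put $\delta=\varphi(y)$. Then $\val(r-y)$ is larger than every real number, so $\st(s)=\st(x)-\delta$.
\end{proof}

\section{Zariski Closures of Constant Points}\label{s:closure}

We now return to characteristic $0$. Fix a constant point $z\in\tH(\cO_\Ob)$, and set $P=\pi\theta(z)\in A(\Omega)$. Let $Y\subset A$ be the Zariski closure of the point of $A^\an$ defined by $P$.

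\begin{thm}\label{t:constant}
If the stabilizer of $Y$ in $A$ is finite, then $Y$ is a point.
\end{thm}

Let $Z\subset H$ be the smallest closed subvariety over $k$ containing $z_0$. It is irreducible, so $Z-Z$ generates a semiabelian subvariety $H'\subset H$. Let $N=\widehat{H'}(\fm_\Ob)$, and for a real number $a>0$, set
\[D_a=\{y\in N_a\mid z_0+y\in Z\}.\]
The next two lemmas say that $D_a$ moves $P$ within $Y$, and that it generates a large subgroup of $N$.

\begin{lem}\label{l:move}
For $y\in D_a$, we have $P+\pi\theta(y)\in Y(\Omega)$.
\end{lem}

\begin{proof}
Because $z$ is constant, the reduction of $z_0$ lies over the generic point of $Z$. The point $z_0+y\in Z(\cO_\Ob)$ has the same reduction, so it factors through $\Spec k(Z)$. Thus $z+y$ is constant. It agrees with $z$ modulo $\fm_\Ob$, and Proposition~\ref{p:transport} applies.
\end{proof}

\begin{lem}\label{l:generate}
There is an integer $c\geq1$ such that, for every $a>0$, the group generated by $D_a$ contains $N_{ca}$.
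\end{lem}

\begin{proof}
We use Robinson's theorem that algebraically closed, nontrivially valued fields admit quantifier elimination \cite{Rob}. It implies that a definable, Zariski dense subset of an irreducible variety has non-empty interior in the valuation topology.

The irreducible variety $Z-z_0$ contains $0$ and generates $H'$. So for some $m$, the sum map $(Z-z_0)^m\to H'$ is dominant. The set $D_1$ is non-empty and open in $(Z-z_0)(\Ob)$, hence Zariski dense in it. Therefore the set of sums of $m$ elements of $D_1$ has non-empty interior in $H'(\Ob)$, and the set of differences of two such sums contains $N_c$ for some integer $c\geq1$.

Let $\kappa\subset\cO_\Ob$ be an algebraically closed field containing $k$ over which $z_0$ is defined. Consider the following assertion about a nonzero element $\zeta\in\fm_\Ob$: every element of $N_{cv(\zeta)}$ is a difference of two sums of $m$ elements of $D_{v(\zeta)}$. It is expressed by a first-order formula with parameters in $\kappa$, and it holds for $\zeta=t$. Since $\kappa$ is trivially valued, the valuation of a nonzero polynomial in $\zeta$ over $\kappa$ is $v(\zeta)$ times its order of vanishing at $0$. So all such $\zeta$ satisfy the same quantifier-free formulas over $\kappa$. The assertion therefore holds for all of them, and we take $\zeta=t^a$.
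\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:constant}]
If $H'=0$, then $z_0\in H(k)$. As multiplication by $p$ is finite, it follows that $z\in\tH(k)$. Then $P\in A(C)$ and $Y$ is a point. We suppose that $H'\neq0$ and derive a contradiction.

Identify $\Lie(E)$ with $\Lie(A)$, and give $\Lie(A)\otimes\Omega$ the norm defined by $\Lie(\cE)$. The point $P$ lies over the generic point of $Y$, so it is a smooth point of $Y_\Omega$. Let $T\subset\Lie(A)\otimes\Omega$ be the tangent space there, translated to the origin. By expanding local equations for $Y$ at $P$ to first order, we find a constant $c_1>0$ such that for all sufficiently small $w\in\Lie(A)\otimes\Omega$,
\begin{equation}\label{e:upper}
P+\exp(w)\in Y(\Omega)\quad\Longrightarrow\quad\dist(w,T)\leq c_1\|w\|^2.
\end{equation}

On the other hand, $T\cap\Lie(A)=0$. Indeed, a vector in this intersection gives an invariant vector field over $C$ which is tangent to $Y$ at its generic point, and therefore preserves the ideal of $Y$. It lies in the Lie algebra of the stabilizer of $Y$, which is zero since $C$ has characteristic $0$. So $\dist(\,\cdot\,,T)$ is a norm on the finite dimensional $C$-vector space $\Lie(A)$. As $C$ is complete, there is a constant $c_2>0$ with
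\begin{equation}\label{e:lower}
\dist(w,T)\geq c_2\|w\|\qquad\text{for all }w\in\Lie(A).
\end{equation}

For $y\in N_1$, the point $\theta(y)$ is zero modulo $\varpi$. Let $\lambda(y)\in\Lie(A)\otimes\Omega$ be its formal logarithm. The map $\lambda$ is a homomorphism. If $\val(y)\geq c_0^m$, then $y\in p^mN_1$ by \eqref{e:valp}, so $\theta(y)$ is zero modulo $\varpi^{m+1}$. Hence $\lambda(y)\to0$ as $\val(y)\to\infty$, and $\pi\theta(y)=\exp\lambda(y)$ once $\val(y)$ is large.

Let $M'=\widehat{H'}(\fm_K)\subset N$. On $M'_1$, the map $\lambda$ takes values in $\Lie(A)$. For large $a$, define
\[\rho(a)=\sup\{\|\lambda(y)\|\mid y\in M'_a\}.\]
This function has the following properties:
\begin{enumerate}
\item $\rho(a)$ is non-increasing and tends to $0$, by the previous paragraph.
\item $\rho(a)>0$. Otherwise $\theta$ would vanish on $M'_a$, so that $M'_a\subset V^{(0)}$, contradicting Lemma~\ref{l:lattice}.
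\item $\rho(2a)\geq|p|\,\rho(a)$, by \eqref{e:valp}.
\item $\|\lambda(y)\|\leq\rho(a)$ for $y\in N_{2a}$. Indeed, lifting its formal coordinates, we can write $y$ as the image under $\st$ of a sequence in $M'_a$, and $\lambda$ commutes with $\st$.
\end{enumerate}

Let $a$ be large. By Lemma~\ref{l:move}, \eqref{e:upper} and the last property,
\[\dist(\lambda(y),T)\leq c_1\rho(a)^2\]
for all $y\in D_{2a}$. By the ultrametric inequality, the same bound holds on the group generated by $D_{2a}$. This group contains $M'_{2ca}$ by Lemma~\ref{l:generate}. Choose $i$ with $2^i\geq2c$. Using \eqref{e:lower}, we get
\[c_2|p|^i\rho(a)\leq c_2\,\rho(2ca)\leq c_1\rho(a)^2.\]
Since $\rho(a)>0$, we conclude that $\rho(a)\geq c_2|p|^i/c_1$ for all large $a$. This contradicts the first property.
\end{proof}

\section{Proximity to Subvarieties}\label{s:main}

We now drop the assumption on the value group of $C$.

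\subsection{Limits of Thin Subgroups}

\begin{thm}\label{t:limit}
Let $C$ be a complete algebraically closed non-archimedean field of characteristic $0$ and residue characteristic $p>0$. Let $A$ be a semiabelian variety over $C$, and let $\Gamma\subset A(C)$ be a thin subgroup. If $\xi\in A^\an$ is a cluster point of a sequence in $\Gamma$, then the Zariski closure of $\xi$ is a coset.
\end{thm}

\begin{proof}
Choose $\cU$ so that $\xi$ is the limit of the sequence $(P_n)$. We make two reductions.

Let $C'$ be a complete algebraically closed extension of $C$ with value group $\R$. Since $A_{C'}^\an\to A^\an$ is a proper map of topological spaces, the $P_n$ have a limit $\xi'\in A_{C'}^\an$ lying over $\xi$. Suppose that the Zariski closure of $\xi'$ is a coset $P+S$ over $C'$. Then $S$ is defined over $C$. The image of $P$ in $(A/S)(C')$ is the limit of the images of the $P_n$, so it is a $C$-point. Hence $P+S$ is defined over $C$, and it is the Zariski closure of $\xi$. We may therefore suppose that $v(C^\times)=\R$.

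Let $Y$ be the Zariski closure of $\xi$. After dividing $A$ by the identity component of the stabilizer of $Y$, we may suppose that this stabilizer is finite. We must show that $Y$ is a point.

As $\pi$ is a covering, we can lift the $P_n$ to points $Q_n\in E(C)$ having a limit in $E^\an$. By Proposition~\ref{p:decomp},
\[Q_n=\theta(x^{(n)})+(t^{\nu_n})^\sharp,\qquad x^{(n)}\in\tH(k)\oplus V,\]
and $\nu_n=\trop(Q_n)$ has a limit $\nu\in\R^\ell$. Let $\mu=(\nu_n-\nu)\in I^\ell$. The coordinates of $\st(t^{\mu/p^m})$ are units, so we may define
\[\tau=\big(\st(t^{\mu/p^m})\big)_m\in\tH(\cO_\Ob).\]
The points $\st((t^{\mu/p^m})^\sharp)$ form an element of $\widetilde{\cE}(\cO_\Omega)$ with the same reduction as $\tau$, because \eqref{e:triv} is the identity on the torus. Hence $\theta(\tau)=\st((t^\mu)^\sharp)$.

Apply Theorem~\ref{t:charp} to the sequence of zeroth components of the $x^{(n)}$ to obtain $\delta$ and $s$. Put
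\[z=\st(x^{(n)})-\delta+\tau\in\tH(\cO_\Ob).\]
Then $z_0=\st(s)+\st(t^\mu)$. Since $L_I(s)$ is $I$-valued, $\st$ maps it onto a subfield of $\cO_\Ob$, and $z_0$ is defined over this subfield. So $z$ is constant.

By construction, $\xi$ is the point of $A^\an$ defined by
\[\pi\theta(z)+\pi\big(\theta(\delta)+(t^\nu)^\sharp\big)\in A(\Omega).\]
The second summand lies in $A(C)$. Thus $Y$ is a translate of the Zariski closure attached to $z$ in Section~\ref{s:closure}, and it is a point by Theorem~\ref{t:constant}.
\end{proof}

\subsection{The Tate--Voloch Property}

\begin{thm}\label{t:criterion}
Let $C$, $A$ and $\Gamma$ be as in Theorem~\ref{t:limit}. If the image of $\Gamma$ in $(A/S)(C)$ is discrete for every semiabelian subvariety $S\subset A$, then every bounded subset of $\Gamma$ has the Tate--Voloch property. Conversely, if $\Gamma$ is bounded and has the Tate--Voloch property, then all of these images are discrete.
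\end{thm}

\begin{proof}
Suppose that the images are discrete, and that $(P_n)$ is a bounded sequence in $\Gamma\setminus X$ with $d(P_n,X)\to0$. Its limit $\xi$ along $\cU$ lies in $X^\an$. By Theorem~\ref{t:limit}, the Zariski closure of $\xi$ is a coset $P+S\subset X$. The images of the $P_n$ in $(A/S)(C)$ converge along $\cU$ to the image of $P$. A discrete subgroup is closed, so almost all of them are equal to the image of $P$. Then almost all $P_n$ lie in $P+S\subset X$, a contradiction.

Conversely, suppose that $\Gamma$ is bounded and that its image in $(A/S)(C)$ is not discrete. Take $P_n\in\Gamma\setminus S$ whose images tend to $0$. Their limit along $\cU$ lies in $S^\an$, so $\inf_n d(P_n,S)=0$.
\end{proof}

\begin{cor}\label{c:tv}
Let $A$ be a semiabelian variety over an algebraically closed field of characteristic $0$, equipped with a non-archimedean absolute value such that $|p|<1$. For every closed subvariety $X\subset A$, there is an $\varepsilon>0$ such that each torsion point $P$ of $A$ either lies on $X$ or obeys $d(P,X)\geq\varepsilon$.
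\end{cor}

\begin{proof}
We may pass to the completion $C$. The torsion subgroup has rank zero. It is bounded: a torsion point lifts to a point of $E(C)$ whose tropicalization lies in a fixed fundamental parallelepiped for $\trop(\Lambda)$ in its real span, and $\trop$ is proper. Its image in any quotient is torsion. This image is discrete, because the exponential provides a torsion-free neighborhood of the origin.
\end{proof}

For groups stable under endomorphisms, the criterion takes a simpler form.

\begin{cor}\label{c:end}
Let $A$ be an abelian variety over $C$, and let $\Gamma\subset A(C)$ be a thin subgroup stable under $\End(A)$. Then $\Gamma$ has the Tate--Voloch property if and only if it is discrete.
\end{cor}

\begin{proof}
By Poincar\'e reducibility, each quotient $A/S$ has a homomorphism to $A$ with finite kernel. It maps the image of $\Gamma$ into $\Gamma$. So if $\Gamma$ is discrete, then so is its image in $A/S$. Now apply Theorem~\ref{t:criterion}.
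\end{proof}

\section{Examples}\label{s:examples}

We close with three kinds of groups of positive rank which have the Tate--Voloch property. Each of them requires $k\neq\Fbar$. The \defi{division hull} of a subgroup is the set of points having a positive multiple in it. In each example, the group is discrete because all of its elements that reduce to the identity are torsion.

\begin{eg}(Linear forms)
Let $C$ be the completed algebraic closure of $\Q(x)$ for the $p$-adic Gauss valuation. Let $\Gamma\subset C^\times$ be the division hull of the group generated by $x$ and $1-x$. It has rank $2$ and consists of units. It is discrete because $x$ and $1-x$ remain multiplicatively independent in $\F_p(x)$. The image of $\Gamma^n$ under a homomorphism $\G_m^n\to\G_m^l$ lies in $\Gamma^l$, so Theorem~\ref{t:criterion} applies to $\Gamma^n$.

In particular, for any $a_1,\dots,a_n\in C$, there is an $\varepsilon>0$ such that for all $u_1,\dots,u_n\in\Gamma$,
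\[\sum_i a_iu_i=0\quad\text{or}\quad\Big|\sum_i a_iu_i\Big|\geq\varepsilon.\]
This extends the theorem of \cite{TV} from roots of unity to all of $\Gamma$.
\end{eg}

\begin{eg}(Finite rank)
Suppose that $k$ is uncountable, and let $A\neq0$ be an abelian variety over $C$ with good reduction $H$. The nonzero endomorphisms of $A$ are countable in number and reduce to nonzero endomorphisms of $H$. So there is a point $\gamma\in A(C)$ whose reduction is killed by none of them. Let $\Gamma$ be the division hull of $\End(A)\gamma$. It has positive finite rank and is stable under $\End(A)$. If $P\in\Gamma$ reduces to $0$ and $mP=\alpha\gamma$ with $m\geq1$, then $\alpha=0$, so $P$ is torsion. By Corollary~\ref{c:end}, $\Gamma$ has the Tate--Voloch property.
\end{eg}

\begin{eg}(Infinite rank)
Again let $k$ be uncountable. Let $C_0=W(k)[1/p]$, and let $C$ be its completed algebraic closure. Let $A\neq0$ be an abelian scheme over $W(k)$ whose special fiber $H$ has $p$-rank zero. Multiplication by $p$ is bijective on $H(k)$, so Lemma~\ref{l:rigid} shows that reduction is an isomorphism
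\[p^\infty A(C_0)\cong H(k).\]
Let $\Gamma\subset A(C)$ be the division hull of this group. It is thin and discrete, and its rank is the cardinality of $k$. Since $A$ has good reduction and $k$ is algebraically closed, every endomorphism of $A_C$ is defined over $C_0$, and so preserves $\Gamma$. By Corollary~\ref{c:end}, $\Gamma$ has the Tate--Voloch property. This group contains all torsion points and meets every residue class of $A(C)$.
\end{eg}

\end{document}
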